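# Stochastic differential equations with non-Lipschitz coefficients on the circle: a Cameron–Martin theorem for the canonical Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malliavin's canonical Brownian motion on the homeomorphisms of the circle solves a stochastic differential equation with log-Lipschitz coefficients. We determine how its law depends on the initial homeomorphism. Modulo Möbius maps, two initial values $\varphi,\psi$ give equivalent laws at a time $t>0$ if $\varphi\circ\psi^{-1}$ belongs to the Weil–Petersson class, and mutually singular laws in every other case. Once the three lowest Fourier modes are added to the noise, the same dichotomy holds on the group itself, for left and right translations. We also prove logarithmic Sobolev and Harnack inequalities with explicit constants. Finally, the process converges as $t\to\infty$ to a measured geodesic lamination, whose crossing probabilities are given by the Rogers dilogarithm.

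## 0. Introduction

Let $\mathcal H$ be the group of orientation preserving homeomorphisms of $S^1=\mathbb R/2\pi\mathbb Z$, with the uniform topology. Fix $\tau\ge0$ and put
$$w_n=\frac1{|n|^3-|n|}\quad(|n|\ge2),\qquad w_0=w_{\pm1}=\tau .$$
Consider the following Itô s.d.e., driven by independent real Brownian motions:
$$dg_t(x)=\sqrt{w_0/2}\,dB^0_t+\sum_{n\ge1}\sqrt{w_n}\,\big(\cos (ng_t(x))\,dB^n_t+\sin (ng_t(x))\,d\tilde B^n_t\big),\qquad g_0(x)=x.\tag{0.1}$$
For $\tau=0$ this is the canonical Brownian motion of Malliavin [Ma]. Its diffusion coefficient satisfies only
$$\|\sigma(x)-\sigma(y)\|^2\le C|x-y|^2\log\frac1{|x-y|}$$
for small $|x-y|$. It is the model for the equations whose flows of homeomorphisms were constructed by Fang and Zhang [FZ]. For (0.1) itself, almost surely $g_t\in\mathcal H$ for all $t$; see [Ma], [Fa], [AR]. The three modes of weight $\tau$ do not affect that construction.

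These results describe how a trajectory depends on its starting point. Equation (0.1) was introduced for a further purpose, which was to obtain measures on which the diffeomorphism group acts (see [Ma], [AM1]). This raises a second question about initial values. The solution started from $\varphi\in\mathcal H$ is $g_t\circ\varphi$. For which $\varphi$ is its law equivalent to that of $g_t$?

Let $G\subset\mathcal H$ be the Möbius group of the unit disc $\mathbb D$, and let $\mathcal T=G\backslash\mathcal H$. Write $\nu_t^\varphi$ for the law of the class of $g_t\circ\varphi$ in $\mathcal T$, and $\nu_t=\nu_t^{\rm id}$. These laws do not depend on $\tau$.

The *Weil–Petersson class* $\rm WP$ consists of those $\varphi\in\mathcal H$ having a quasiconformal extension to $\mathbb D$ whose Beltrami coefficient is square integrable for the hyperbolic area. It is a group [Cu], [TT]. By [Sh], $\varphi\in{\rm WP}$ if and only if $\varphi$ is absolutely continuous and $\log\varphi'\in H^{1/2}$.

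Our main result is that, for all $\varphi,\psi\in\mathcal H$ and $t,t'>0$,
$$\nu_t^\varphi\sim\nu_{t'}^\psi\ \text{ if } t=t' \text{ and }\varphi\circ\psi^{-1}\in{\rm WP},\qquad \nu_t^\varphi\perp\nu_{t'}^\psi\ \text{ otherwise.}\tag{0.2}$$
No regularity of $\varphi$ or $\psi$ is assumed. Right translation by $\psi^{-1}$ reduces (0.2) to the case $\psi={\rm id}$. For $\tau>0$, the law of $g_t$ on $\mathcal H$ itself is quasi-invariant, on the left or on the right, under exactly the elements of $\rm WP$.

The closest earlier work is that of Airault and Malliavin [AM2], who studied the quasi-invariance of these measures through the Riemannian geometry of the quotient. The idea that finite Ricci curvature should govern the problem is theirs, and we claim no priority for smooth translations. That curvature was computed in [BR], [KY] and [TT]. For loop groups, the corresponding inequality and quasi-invariance are due to Driver and Lohrenz [DL] and Driver [Dr]. For the weldings of SLE loops, a different family of random homeomorphisms, see [FS] and [Fn]. To our knowledge, the exact class of admissible translations for (0.1), the singularity of all the others, and the limit at infinite time have not been determined before.

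We proceed as follows. In section 1, we show that the cross ratios of finitely many points form a diffusion on a complete Riemannian manifold. In section 2, we prove for this diffusion a Bochner identity whose curvature term is $-13/12$, whatever the number of points. This avoids stochastic parallel transport in infinite dimension. Section 3 contains the first half of (0.2), which is deduced from Wang's Harnack inequality in the manner of Driver and Gordina [DG]. Section 4 contains the second half. It rests on a variance bound for integrals of cross ratios which is uniform over all initial homeomorphisms. In section 5, we identify the limit of the process as $t\to\infty$.

## 1. Motion of cross ratios

Let $|xy|=2|\sin\frac{x-y}2|$ be the chordal distance. For $N\ge4$, let $\mathcal C_N$ be the set of $N$-tuples of distinct points in positive cyclic order, and let $M_N=G\backslash\mathcal C_N$. The $N$-point motion of (0.1) stays in $\mathcal C_N$ and has generator
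$$\mathcal L=\frac12\sum_{u,v}V(x_u-x_v)\,\partial_u\partial_v,\qquad V(z)=\frac12\sum_{n\in\mathbb Z}w_ne^{inz}.$$
Summing the series by partial fractions gives
$$V(0)=\tfrac14+\tfrac32\tau,\qquad V(0)-V(x-y)=\tfrac12|xy|^2\big(\tfrac34+\tau-\log|xy|\big).\tag{1.1}$$

For a real smooth function $f$ on $\mathcal C_N$, put $f_u=\partial_uf$ and $p_n=\sum_uf_ue^{inx_u}$. Define
$$\Gamma(f,h)=\sum_{u,v}V(x_u-x_v)f_uh_v,\qquad \Gamma(f)=\Gamma(f,f)=\frac12\sum_nw_n|p_n|^2 .\tag{1.2}$$
The Lie algebra of $G$ is spanned by the modes $|n|\le1$. Hence $f$ is $G$-invariant, that is, a function on $M_N$, exactly when $p_{-1}=p_0=p_1=0$ identically.

For $Q=(a,b,c,d)\in\mathcal C_4$, define the cross ratio $\chi\in(0,1)$, the shear $s$ and the quantity $\beta$ by
$$\chi=\frac{|ab||cd|}{|ac||bd|},\qquad s=\log\frac{|ab||cd|}{|bc||da|}=\log\frac{\chi}{1-\chi},\qquad \beta=\log\frac{|ac||bd|}{|bc||da|}=\log(1+e^s).$$
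Passing to $Q^\perp=(b,c,d,a)$ changes $s$ into $-s$. The shears $s_j=s(x_1,x_j,x_{j+1},x_{j+2})$, $2\le j\le N-2$, identify $M_N$ with $\mathbb R^{N-3}$. Put
$$H(\chi)=-\chi\log\chi-(1-\chi)\log(1-\chi),\qquad A(s)=\frac{H(\chi)}{\chi(1-\chi)}.$$
The function $A$ is smooth, even and positive. It has a bounded derivative, and $A(s)=|s|+O(1)$.

**Proposition 1.1.** *The operator $\mathcal L$ induces an operator on $M_N$ which does not depend on $\tau$. The induced operator has the form $\frac12(\Delta+Z)$, for a smooth vector field $Z$ and a complete Riemannian metric with $|\nabla f|^2=\Gamma(f)$. Moreover*
$$\mathcal Ls=\tfrac12s,\qquad \mathcal L\beta=\tfrac12\beta,\qquad\Gamma(s)=A(s).\tag{1.3}$$
*If $\tau>0$, then $\mathcal L$ also has this form on $\mathcal C_N$.*

**Proof.** The second derivative of $\log|xy|$ in $x$ is $-|xy|^{-2}$. By (1.1),
$$\mathcal L\log|x_ux_v|=\tfrac12\big(\log|x_ux_v|-\tfrac34-\tau\big).$$
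This gives the first two identities in (1.3).

For invariant $f$ and $h$, the modes $|n|\le1$ drop out of (1.2), so
$$\Gamma(f,h)=\frac12\sum_{u,v}|x_ux_v|^2\log|x_ux_v|\;f_uh_v.\tag{1.4}$$
A Möbius map $m$ satisfies $|m(x)m(y)|^2=m'(x)m'(y)|xy|^2$. Changing variables by $m$ in (1.4) therefore only adds $\frac12\log m'(x_u)+\frac12\log m'(x_v)$ to the logarithm. These terms contribute nothing, since $\sum_v|x_ux_v|^2h_v=0$, and likewise for $f$. Thus $\Gamma(f,h)$ is invariant. By the chain rule in the coordinates $s_j$, the operator $\mathcal L$ descends to $M_N$ and does not involve $\tau$ there.

The same change of variables shows that (1.4) holds on the real line with Euclidean distances. At $Q=(0,\chi,1,\infty)$, the derivatives of $\chi$ in the three finite points are $-(1-\chi)$, $1$ and $-\chi$. The last point contributes zero in the limit. Hence $\Gamma(\chi)=\chi(1-\chi)H(\chi)$, which is the third identity in (1.3).

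Suppose that $f$ is invariant or that $\tau>0$. If $\Gamma(f)$ vanishes at a point, then all the $p_n$ vanish there, and so does $df$. This proves ellipticity, and hence the form $\frac12(\Delta+Z)$.

On $M_N$, the function $\sum_j(1+s_j^2)^{1/4}$ is proper and has bounded gradient by (1.3). So the metric is complete. On $\mathcal C_N$, use $\sum_{u<v}(1+\log^2|x_ux_v|)^{1/4}$ and (1.1) in the same way. ∎

In particular, $s_t=s(g_tQ)$ solves
$$ds_t=\tfrac12s_t\,dt+\sqrt{A(s_t)}\,dW_t .\tag{1.5}$$
Let $P_t$ be the semigroup of (1.5). By a *test function* we mean a smooth function $\eta$ on $\mathbb R$ whose derivative has compact support.

**Lemma 1.2.** *(i) The processes $e^{-t/2}s_t$ and $e^{-t/2}\log(1+e^{\pm s_t})$ are martingales. Their variances are at most $C(1+|s_0|)$, uniformly in $t$.*

*(ii) If $\eta$ is a nondecreasing, nonconstant test function, then $P_t\eta$ is $C^1$ and $(P_t\eta)'>0$ everywhere.*

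**Proof.** The coefficients of (1.5) are smooth and Lipschitz, so the martingale property follows from (1.3). Since $|s|\le\log(1+e^s)+\log(1+e^{-s})\le|s|+2$, we get $E|s_t|\le e^{t/2}(|s_0|+2)$. Each of the three brackets has mean at most $\int_0^\infty e^{-t}EA(s_t)\,dt$. This proves (i).

For (ii), we have $(P_t\eta)'(s_0)=E[\eta'(s_t)\,\partial s_t/\partial s_0]$. The derivative of the flow is positive, and the law of $s_t$ has full support. ∎

## 2. Curvature and functional inequalities

Put $\Gamma_2(f)=\mathcal L\,\Gamma(f)-2\Gamma(f,\mathcal Lf)$. This is the form of Bakry and Émery [BE] for $\Delta+Z$.

**Theorem 2.1.** *For every $N\ge4$ and every smooth $f$ on $M_N$,*
$$\Gamma_2(f)\ge-\frac{13}{12}\,\Gamma(f).$$
*If $\tau>0$, there is a constant $K_\tau>0$, independent of $N$, such that $\Gamma_2(f)\ge-K_\tau\Gamma(f)$ for every smooth $f$ on $\mathcal C_N$.*

**Proof.** Throughout the proof, $n=k+l$.

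**Step 1: Fourier expansion.** Write $x_{uv}=x_u-x_v$ and $\Theta=(V(0)-V)V''$, with $\Theta(0)=0$. Direct differentiation gives
$$\begin{aligned}\Gamma_2(f)={}&\sum\Theta(x_{uv})f_uf_v+\sum V(x_{uv})V(x_{u'v'})f_{uu'}f_{vv'}\\&+2\sum\big[V'(x_{ur})V(x_{uv})-V'(x_{ur})V(x_{rv})-V'(x_{uv})V(x_{ur})\big]f_{uv}f_r .\end{aligned}$$
The Fourier series of $V$ and $V'$ converge absolutely. So does that of $\Theta$, because $\Theta\in H^1$ by (1.1). The coefficients of $\Theta$ are
$$\hat\Theta_n=-\tfrac12V(0)\,n^2w_n+\tfrac18\sum_{k+l=n}w_kw_l(k^2+l^2).$$

Let $R_{kl}=-i\sum_{u,v}f_{uv}e^{ikx_u+ilx_v}$, which is symmetric and bounded in $(k,l)$. The three terms in the square bracket contribute $R_{kl}\bar p_n$ with the respective coefficients
$$-\tfrac12nw_nw_l,\qquad \tfrac12kw_kw_l,\qquad -\tfrac12lw_nw_l.$$
After symmetrizing in $k$ and $l$, we obtain
$$\Gamma_2(f)=\sum_n\hat\Theta_n|p_n|^2+\frac14\sum_{k,l}w_kw_l|R_{kl}|^2+\frac14\sum_{k,l}\kappa_{kl}\,{\rm Re}(R_{kl}\bar p_n),\tag{2.1}$$
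where
$$\kappa_{kl}=nw_kw_l-w_n\big[(n+k)w_k+(n+l)w_l\big].$$

When $w_kw_l>0$, put $h_{kl}=\kappa_{kl}/(2w_kw_l)$. This is symmetric, and $h_{-k,-l}=-h_{kl}$. To compute it, we use the cocycle identity for $\omega(j)=j^3-j$:
$$(k-l)\,\omega(n)=(n+l)\,\omega(k)-(n+k)\,\omega(l).\tag{2.2}$$
For $|k|,|l|\ge2$ it gives
$$h_{kl}=\begin{cases}n/2&\text{if }|n|\le1,\\ k&\text{if }n\ge2,\ k\le-2,\\ l-(n+k)\dfrac{w_n}{w_l}=k-(n+l)\dfrac{w_n}{w_k}&\text{if }k,l\ge2.\end{cases}\tag{2.3}$$
If $2\le k\le l$, then $0\le(n+l)w_n/w_k\le2k$. Hence $|h_{kl}|\le\min(|k|,|l|)$ in all these cases. Therefore $\sum w_kw_lh_{kl}^2<\infty$, and we may complete the square in (2.1).

**Step 2: invariant functions.** By Proposition 1.1 we may take $\tau=0$. Differentiating the identities $p_k=0$, $|k|\le1$, gives $R_{kl}=-kp_n$ for $|k|\le1$. Substitute this in (2.1), and complete the square in the other terms. The result is
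$$\Gamma_2(f)=\frac14\sum_{|k|,|l|\ge2}w_kw_l\,|R_{kl}+h_{kl}p_n|^2+\sum_{|n|\ge2}\rho_n|p_n|^2.\tag{2.4}$$
Here $\rho_{-n}=\rho_n$, and for $n\ge2$,
$$\rho_n=-\tfrac18n^2w_n+\tfrac18\sum_{k+l=n}w_kw_l(k^2+l^2-2h_{kl}^2)+\tfrac12w_n\big[(2n-1)w_{n-1}-(2n+1)w_{n+1}\big].\tag{2.5}$$

We evaluate the middle term in two parts. By (2.3), (2.2) and $\sum_{j\ge2}w_j=\frac14$, the pairs with a negative index contribute
$$\begin{aligned}\frac n4\sum_{j\ge2}(n+2j)w_jw_{n+j}&=\frac n4w_n\sum_{j\ge2}\big[(2n+j)w_{n+j}+(n-j)w_j\big]\\&=\frac18n^2w_n-\frac n4w_n\sum_{k=2}^{n+1}(n+k)w_k .\end{aligned}$$

For $k,l\ge2$, write (2.3) as $h_{kl}=l-U=k-U'$. Then $k^2+l^2-2h_{kl}^2=n(U+U')-2UU'$. These pairs contribute
$$\frac n4w_n\sum_{k=2}^{n-2}(n+k)w_k-\frac14w_n^2\sum_{k=2}^{n-2}(n+k)(2n-k).$$

Add the two parts in (2.5). Using $(n+2)w_{n+1}=(n-1)w_n$ and, for $n\ge3$, $(n-2)w_{n-1}=(n+1)w_n$, we find
$$\rho_n=-\frac14w_n^2\sum_{k=-1}^{n-2}(n+k)(2n-k)=-\frac14w_n^2\cdot\frac{13}6(n^3-n)=-\frac{13}{24}w_n .$$
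The finite sum is the one that occurs in [BR]. By (1.2), the last term of (2.4) equals $-\frac{13}{12}\Gamma(f)$.

**Step 3: the case $\tau>0$.** Now all the weights are positive, and $f$ is arbitrary. For $|k|\le1$ and $n\ge3$, identity (2.2) gives
$$h_{kl}=k-(n+l)w_n/(2\tau)=O(1).$$
We may therefore complete the square in every term of (2.1). This gives $\Gamma_2(f)\ge\sum_n\rho_n^\tau|p_n|^2$, with finite coefficients $\rho^\tau_n=\rho^\tau_{-n}$ that do not depend on $N$. Comparing with (2.5), for $n\ge3$,
$$\rho_n^\tau=\rho_n+\frac\tau4\sum_{|k|\le1}\big[(n-k)^2w_{n-k}-n^2w_n\big]+O(n^{-3}).$$
The sum is a second difference of $n/(n^2-1)$, so it is $O(n^{-3})$. Hence $\rho_n^\tau\ge-\frac12K_\tau w_n$ for all $n$ and some $K_\tau>0$. ∎

We shall use the following standard theorem ([BE], [W1]; see [W2, §2.3] for a general vector field $Z$). Let $T_t$ be the semigroup of $\frac12(\Delta+Z)$ on a complete connected Riemannian manifold with distance $\varrho$. Suppose that $\Gamma_2\ge-K\Gamma$ with $K>0$, and put $c_t=(e^{Kt}-1)/K$. Then, for bounded smooth $f$ with bounded gradient,
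$$T_tf^2-(T_tf)^2\le c_t\,T_t|\nabla f|^2,\qquad T_t(f^2\log f^2)-T_tf^2\log T_tf^2\le2c_t\,T_t|\nabla f|^2.\tag{2.6}$$
Moreover, for bounded Borel $f\ge0$ and $p>1$,
$$(T_tf(x))^p\le T_tf^p(y)\,\exp\Big(\frac{pK\varrho(x,y)^2}{2(p-1)(1-e^{-Kt})}\Big).\tag{2.7}$$

A *cylinder function* on $\mathcal T$ is a function $F(h)=f(h(x_1),\dots,h(x_N))$, where $f$ is smooth on $M_N$ and both $f$ and $\Gamma(f)$ are bounded. We write $|\nabla F|^2=\Gamma(f)$.

**Corollary 2.2.** *Let $c_t=\frac{12}{13}(e^{13t/12}-1)$. For every $\varphi\in\mathcal H$, every $t>0$ and every cylinder function $F$,*
$${\rm Var}_{\nu_t^\varphi}(F)\le c_t\int|\nabla F|^2d\nu_t^\varphi,\qquad{\rm Ent}_{\nu_t^\varphi}(F^2)\le2c_t\int|\nabla F|^2d\nu_t^\varphi .$$

**Proof.** Apply (2.6) on $M_N$, using Proposition 1.1 and Theorem 2.1. ∎

## 3. Equivalence for Weil–Petersson initial values

For a vector field $v=\sum\hat v_ne^{inx}$, put $\|v\|^2=4\sum_{n\ge2}(n^3-n)|\hat v_n|^2$.

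We recall from [TT] that $G\backslash{\rm WP}$ is a connected Hilbert manifold. It carries a right invariant Riemannian metric, the Weil–Petersson metric, which we normalize to be $\|v\|^2$ at the identity. Represent each class by the homeomorphism $h$ that fixes three given points. Then the evaluations $h\mapsto h(x)$ are smooth, by the Ahlfors–Bers theorem [AB]. Along a $C^1$ path $h_r$ we thus have
$$\partial_rh_r(x)=v_r(h_r(x)),\tag{3.1}$$
where $v_r$ vanishes at the three points and $\|v_r\|$ is the speed of the path. Let $d(\varphi)<\infty$ be the distance from the identity to the class of $\varphi\in{\rm WP}$.

**Theorem 3.1.** *Let $\varphi\in{\rm WP}$ and $t>0$. Then $\nu_t^\varphi$ and $\nu_t$ are equivalent. With $K=13/12$, for every $q>1$,*
$$\int\Big(\frac{d\nu_t^\varphi}{d\nu_t}\Big)^qd\nu_t\le\exp\Big(\frac{q(q-1)K\,d(\varphi)^2}{2(1-e^{-Kt})}\Big).\tag{3.2}$$
*If $\tau>0$, the laws of $g_t\circ\varphi$ and of $\varphi\circ g_t$ on $\mathcal H$ are equivalent to the law of $g_t$, with densities in every $L^q$, $q<\infty$.*

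**Proof.** Fix a dense sequence of distinct points in $S^1$. Let $\pi_N(h)\in M_N$ be the class of the image under $h$ of the first $N$ points, arranged in cyclic order. The $\sigma$-fields generated by the $\pi_N$ increase, and together they generate the Borel field of $\mathcal T$.

For invariant $f$, the Cauchy–Schwarz inequality gives
$$\Big|\sum_uf_uv(x_u)\Big|=\Big|\sum_{|n|\ge2}\hat v_np_n\Big|\le\|v\|\,\Gamma(f)^{1/2}.$$
By (3.1), $\pi_N$ does not increase the length of paths. Therefore $\varrho(\pi_N\varphi,\pi_N{\rm id})\le d(\varphi)$.

Apply (2.7) with $p=q/(q-1)$. By duality, the law of $\pi_N$ under $\nu_t^\varphi$ has a density $D_N$ with respect to its law under $\nu_t$, and $D_N$ satisfies the bound (3.2). The sequence $D_N\circ\pi_N$ is a $\nu_t$-martingale which is bounded in $L^q$. Its limit is a density of $\nu_t^\varphi$ and satisfies (3.2). Exchanging the two starting points gives the reverse absolute continuity.

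Now let $\tau>0$. We repeat the argument on $\mathcal C_N$, with $K_\tau$ in place of $K$ and the norm $\|v\|_\tau^2=2\sum_n|\hat v_n|^2/w_n$. The seminorm $\|v\|$ controls the uniform norm of $\sum_{|n|\ge2}\hat v_ne^{inx}$. So if $v$ vanishes at the three given points, its three low modes are controlled too, and $\|v\|_\tau\le C\|v\|$.

Write $\varphi=m\circ h_1$, where $m\in G$ and $h_1$ fixes the three points. Join the identity to $h_1$ by a path as in (3.1). Then join $h_1$ to $\varphi$ by $m_r\circ h_1$, with $m_r$ a smooth path in $G$. The images of this path in the spaces $\mathcal C_N$ have lengths bounded uniformly in $N$. This proves the assertion for $g_t\circ\varphi$.

Finally, $g_t^{-1}$ has the same law as $g_t$. Indeed, as in [Ma] and [Fa], $g_t$ is the uniform limit in probability of the smooth flows obtained by damping the high modes. For those flows the Itô and Stratonovich forms coincide, so the symmetry follows by time reversal. Inversion is continuous on $\mathcal H$, so the symmetry passes to the limit. Since $\varphi\circ g_t=(g_t^{-1}\circ\varphi^{-1})^{-1}$, the assertion for $\varphi\circ g_t$ follows. ∎

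**Remark 3.2.** For $\tau=0$ we prove equivalence on $\mathcal T$ only. On $\mathcal H$ the generator is then degenerate in the three Möbius directions, and Step 3 of Theorem 2.1 does not apply. The singularity theorem below holds on $\mathcal H$ for every $\tau\ge0$.

## 4. Singularity for all other initial values

**Theorem 4.1.** *Let $\varphi\in\mathcal H$ and $t,t'>0$. If $\nu_t^\varphi$ and $\nu_{t'}$ are not mutually singular, then $t=t'$ and $\varphi\in{\rm WP}$. Consequently, if $\varphi\notin{\rm WP}$, the laws of $g_t\circ\varphi$ and of $\varphi\circ g_t$ are singular with respect to the law of $g_t$.*

On $\mathcal C_4$ we use the $G$-invariant measure
$$dQ=\frac{da\,db\,dc\,dd}{|ac|^2|bd|^2}.$$
The action of $G$ is free and proper. Choose a smooth family of quadruples $Q_\sigma$ with $s(Q_\sigma)=\sigma$. In the coordinates $Q=mQ_\sigma$, we have $dQ=j(\sigma)\,dm\,d\sigma$, where $dm$ is Haar measure and $j$ is continuous and positive. Put $\mathcal Q_R=\{Q:|s(Q)|\le R\}$. This set has infinite measure for every $R>0$.

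We first express gradients by holomorphic functions. For invariant $f$, put $z_u=e^{ix_u}$ and
$$\Phi_f(z)=\sum_{n\ge2}\bar p_nz^{n-2}=\sum_u\frac{f_u\bar z_u}{z_u-z}.$$
Since $\int_{\mathbb D}|z|^{2n-4}(1-|z|^2)^2\,d^2z=2\pi w_n$ for $n\ge2$, we have
$$\Gamma(f)=\frac1{2\pi}\int_{\mathbb D}|\Phi_f(z)|^2(1-|z|^2)^2\,d^2z.\tag{4.1}$$

The relations $p_{-1}=p_0=p_1=0$ say that $\Phi_f=O(z^{-4})$ at infinity. Write $\Phi_Q$ for $\Phi_s$ at the quadruple $Q$. It is a constant divided by $\prod_u(z-z_u)$. From $|\partial_as|=|bd|/(|ab||ad|)$ we get
$$|\Phi_Q(z)|=\frac{|ac||bd|}{\prod_{u=1}^4|z-z_u|}.\tag{4.2}$$
Consequently $|\Phi_Q(z)|(1-|z|^2)^2$ is unchanged when one Möbius map is applied to both $Q$ and $z$. Also, $\int_{\mathbb D}|\Phi_Q|\,d^2z$ is a finite continuous function of $s(Q)$.

The next lemma is the main point. Its constant does not depend on the homeomorphism, because the proof uses only the cyclic order.

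**Lemma 4.2.** *For all $R,R'>0$ there is a constant $C$ such that, for every $h\in\mathcal H$ and $z\in\mathbb D$,*
$$\int_{\mathcal Q_R}\mathbf 1_{\{|s(hQ)|\le R'\}}\,|\Phi_{hQ}(z)|\,(1-|z|^2)^2\,dQ\le C.$$

**Proof.** Say that $Q$ *separates* three points if they lie in three different components of $S^1\setminus Q$. We claim that
$$\int_{\mathcal Q_R}\mathbf 1_{\{Q\text{ separates }o,x,y\}}\,dQ\le C_R\qquad\text{for all distinct }o,x,y.\tag{4.3}$$
Under $m\mapsto m^{-1}(o,x,y)$, Haar measure becomes a fixed multiple of
$$\frac{d\theta_1d\theta_2d\theta_3}{|\theta_1\theta_2||\theta_2\theta_3||\theta_3\theta_1|}$$
on the triples of the same orientation. We must integrate this over products of three different arcs of $Q_\sigma$. The only singularities have the form $1/|\theta\theta'|$, with $\theta$ and $\theta'$ on opposite sides of a vertex. They are integrable, uniformly for $|\sigma|\le R$. This proves (4.3).

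After replacing $h$ by $m\circ h$ for a suitable $m\in G$, we may assume that $z=0$. Fix $o\in S^1$. For almost every $Q$, the point $o$ is not a vertex of $hQ=(a,b,c,d)$. One of the two pairs of opposite arcs of $hQ$ then avoids $o$; call it $I,I'$.

The product of the chords of $I$ and $I'$ is either $\chi|ac||bd|$ or $(1-\chi)|ac||bd|$, where $\chi=\chi(hQ)$. If $|s(hQ)|\le R'$, formula (4.2) therefore gives
$$|\Phi_{hQ}(0)|\le(1+e^{R'})\,|I|\,|I'|\le(1+e^{R'})\iint\mathbf 1_{\{hQ\text{ separates }o,x,y\}}\,dx\,dy.$$
Now $hQ$ separates $o,x,y$ exactly when $Q$ separates their preimages under $h$. Integrate in $Q$ and apply (4.3). ∎

**Lemma 4.3.** *Let $\eta$ be a test function. Let $\alpha$ be a bounded Borel function with compact support in $\mathcal Q_R$, and put*
$$F(h)=\int\alpha(Q)\,\eta(s(hQ))\,dQ.$$
*Then, for every $\varphi\in\mathcal H$,*
$${\rm Var}_{\nu_t^\varphi}(F)\le C(t,R,\eta)\int\alpha^2\,dQ.$$

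**Proof.** Corollary 2.2 applies to finite sums $\sum_i\alpha_i\eta(s(hQ_i))$. Both sides of its first inequality are quadratic forms in the measure $\sum_i\alpha_i\delta_{Q_i}$. Their kernels are bounded and continuous, by (1.2) and (1.3). The inequality therefore extends to the measure $\alpha(Q)\,dQ$.

By (4.1), it now suffices to bound, uniformly in $h$, the quantity
$$\int_{\mathbb D}\Big|\int\alpha(Q)\,\eta'(s(hQ))\,\Phi_{hQ}(z)\,dQ\Big|^2(1-|z|^2)^2\,d^2z.$$
Apply the Cauchy–Schwarz inequality in $Q$ with the weight $|\eta'(s(hQ))\Phi_{hQ}(z)|$, and then Lemma 4.2. The quantity is at most
$$C\int\alpha(Q)^2\,|\eta'(s(hQ))|\int_{\mathbb D}|\Phi_{hQ}|\,d^2z\,dQ\le C'\int\alpha^2\,dQ,$$
since $\eta'$ has compact support. ∎

The last lemma is deterministic. It is a Möbius invariant relative of the criterion in [WHS]. The use of the Douady–Earle extension for the class $\rm WP$ goes back to Cui [Cu]. For $h\in\mathcal H$, put
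$$J_h(Q)=\min\big(|s(hQ)-s(Q)|^2,\,1\big).$$
This does not depend on which vertex of $Q$ is listed first.

**Lemma 4.4.** *If $\int_{\mathcal Q_R}J_\varphi\,dQ<\infty$ for every $R$, then $\varphi\in{\rm WP}$.*

**Proof. Step 1: distance to the Möbius group.** Regard the elements of $\mathcal H$ as maps of the unit circle in $\mathbb C$, and let
$$\delta(h)=\inf_{m\in G}\|m\circ h-{\rm id}\|_{L^1}.$$
Choose six closed arcs $I_1,\dots,I_6$ at mutual distances at least $2\varepsilon>0$. Let $\mathcal K\subset\mathcal C_4$ be the compact set of quadruples whose mutual distances are at least $\varepsilon$. We claim that
$$\delta(h)^2\le C\int_{\mathcal K}J_h\,dQ.\tag{4.4}$$

One vertex of a quadruple is a smooth function of the other three and of the shear. So if $a,b,c,x$, put in cyclic order, form a quadruple $Q\in\mathcal K$, then every $k\in\mathcal H$ satisfies
$$|k(x)-x|\le C\big(J_k(Q)^{1/2}+|k(a)-a|+|k(b)-b|+|k(c)-c|\big).\tag{4.5}$$
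Indeed, this is a local Lipschitz bound when the sum on the right is small, and it is trivial otherwise.

Take $a_i\in I_i$, and choose $m\in G$ so that $k=m\circ h$ fixes $a_1,a_2,a_3$. Then $J_k=J_h$. Apply (4.5) with the triple $(a_1,a_2,a_3)$ to each of $a_4,a_5,a_6$. Every point $x$ is at distance at least $\varepsilon$ from $I_1\cup I_2\cup I_3$ or from $I_4\cup I_5\cup I_6$. Apply (4.5) to $x$ with the corresponding triple. Squaring, integrating in $x$ and averaging over the $a_i$ gives (4.4).

**Step 2: the extension.** We recall from [DE] that each $h\in\mathcal H$ has an extension $E(h)$, which is a homeomorphism of $\overline{\mathbb D}$ and an orientation preserving diffeomorphism of $\mathbb D$. It satisfies $E(m'\circ h\circ m)=m'\circ E(h)\circ m$ for $m,m'\in G$. The point $E(h)(z)$ is the unique zero $w\in\mathbb D$ of
$$D_h(z,w)=\frac1{2\pi}\int_{|\zeta|=1}\frac{h(\zeta)-w}{1-\bar wh(\zeta)}\;\frac{1-|z|^2}{|z-\zeta|^2}\,|d\zeta| .$$
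Let $\mu_h$ be the Beltrami coefficient of $E(h)$.

We have $D_{\rm id}(z,w)=(z-w)/(1-\bar wz)$. On $\{|z|,|w|\le\frac12\}$, the $C^1$ norm of $D_h-D_{\rm id}$ is at most $C\|h-{\rm id}\|_{L^1}$. By the implicit function theorem,
$$|\mu_h(0)|\le C\|h-{\rm id}\|_{L^1}$$
when this norm is small. Since $|\mu_h|<1$, the bound holds in all cases after increasing $C$.

By the Möbius covariance of $E$ and by (4.4), for every $m\in G$,
$$|\mu_\varphi(m(0))|^2\le C\,\delta(\varphi\circ m)^2\le C\int_{m\mathcal K}J_\varphi\,dQ.\tag{4.6}$$

All the sets $m\mathcal K$ lie in one $\mathcal Q_R$, and they leave every compact set as $m\to\infty$. Thus $\mu_\varphi(z)\to0$ as $|z|\to1$. Since $|\mu_\varphi|$ is continuous and less than $1$, we get $\sup|\mu_\varphi|<1$. So $E(\varphi)$ is quasiconformal.

The Haar measure of $\{m:Q\in m\mathcal K\}$ is bounded uniformly in $Q$. Integrating (4.6) over $G$ shows that $\mu_\varphi$ is square integrable for the hyperbolic area. ∎

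**Proof of Theorem 4.1.** Put $\nu=\nu_t^\varphi$ and $\nu'=\nu_{t'}$. Suppose that $\nu\wedge\nu'$ has mass $\varepsilon>0$. For bounded $F$, integrate the inequality
$$|\nu(F)-\nu'(F)|^2\le2|F-\nu(F)|^2+2|F-\nu'(F)|^2$$
against $\nu\wedge\nu'$. This gives
$$\varepsilon\,|\nu(F)-\nu'(F)|^2\le2\,{\rm Var}_\nu(F)+2\,{\rm Var}_{\nu'}(F).$$
Take $F$ as in Lemma 4.3. Since $\alpha$ is arbitrary, we conclude that for every test function $\eta$ and every $R$,
$$\int_{\mathcal Q_R}\big|P_t\eta(s(\varphi Q))-P_{t'}\eta(s(Q))\big|^2\,dQ<\infty.\tag{4.7}$$

We first show that $t=t'$. Choose countably many test functions which separate the probability measures on $[-\infty,\infty]$. As $\mathcal Q_1$ has infinite measure, there is a sequence $Q_i\in\mathcal Q_1$ along which the integrand of (4.7) tends to zero for each of them. Passing to a subsequence, we may assume that $s(Q_i)\to\sigma\in[-1,1]$ and $s(\varphi Q_i)\to\sigma'\in[-\infty,\infty]$.

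By Lemma 1.2(i), $P_t(s,\cdot)$ tends to $\delta_{\pm\infty}$ as $s\to\pm\infty$. Hence $\sigma'$ is finite and $P_t(\sigma',\cdot)=P_{t'}(\sigma,\cdot)$. By Lemma 1.2(i) again, for both signs,
$$e^{t/2}\log(1+e^{\pm\sigma'})=e^{t'/2}\log(1+e^{\pm\sigma}).$$
If $t\ne t'$, these two equalities give both $\sigma'<\sigma$ and $\sigma'>\sigma$. So $t=t'$.

Now take $\eta$ nondecreasing and nonconstant. By Lemma 1.2(ii), there is $c_R>0$ such that
$$|P_t\eta(s')-P_t\eta(s)|\ge c_R\min(|s'-s|,1)\qquad(|s|\le R,\ s'\in\mathbb R).$$
Thus (4.7) implies the hypothesis of Lemma 4.4, and $\varphi\in{\rm WP}$.

Singularity on $\mathcal T$ implies singularity on $\mathcal H$. The statement about $\varphi\circ g_t$ follows by inversion, as in section 3. ∎

Theorems 3.1 and 4.1 together prove (0.2).

## 5. Behaviour at infinity

Identify the geodesics of $\mathbb D$ with unordered pairs of distinct points of $S^1$. For $Q=(a,b,c,d)$, let $B(Q)$ be the box of geodesics joining $[a,b]$ to $[c,d]$.

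The *Liouville current* $\ell_h$ of $h\in\mathcal H$ is the pull-back by $h$ of the measure $dx\,dy/|xy|^2$. It satisfies
$$\ell_h(B(Q))=\beta(hQ).$$
It depends only on the class of $h$ in $\mathcal T$, and it determines that class.

Bonahon [Bo] described Thurston's boundary of Teichmüller space by limits of rescaled Liouville currents. The next theorem says that the canonical Brownian motion converges to the boundary in this sense. For random walks on mapping class groups, such convergence is due to Kaimanovich and Masur [KM]. Let
$$L(\chi)=-\frac12\int_0^\chi\Big(\frac{\log(1-x)}x+\frac{\log x}{1-x}\Big)dx$$
be the Rogers dilogarithm, so that $L(1)=\pi^2/6$.

**Theorem 5.1.** *Let $\varphi\in\mathcal H$. Almost surely, $e^{-t/2}\ell_{g_t\circ\varphi}$ converges vaguely to a Radon measure $\lambda^\varphi$ as $t\to\infty$. The limit has the following properties.*

*(i) Its support is almost surely a geodesic lamination whose complementary regions are ideal triangles.*

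*(ii) $E\lambda^\varphi=\ell_\varphi$, and for every $Q\in\mathcal C_4$,*
$$P\big(\lambda^\varphi(B(Q))>0\big)=\frac6{\pi^2}\,L\big(\chi(\varphi Q)\big).$$

*(iii) The law of $\lambda^\varphi$ depends only on the class of $\varphi$ in $\mathcal T$, and it determines that class. The laws of $\lambda^\varphi$ and $\lambda^\psi$ are equivalent if $\varphi\circ\psi^{-1}\in{\rm WP}$.*

**Proof.** By Lemma 1.2(i), $e^{-t/2}\beta(g_t\varphi Q)$ converges almost surely and in $L^2$. Its limit $b(Q)$ has mean $\beta(\varphi Q)$.

Fix a countable dense set $D\subset S^1$. The convergence holds simultaneously for all boxes with vertices in $D$. Approximating continuous functions with compact support by step functions on these boxes gives vague convergence to a Radon measure $\lambda=\lambda^\varphi$.

For fixed $Q$, both $b(Q)$ and $\lambda(B(Q))$ lie between the values of $b$ on a slightly smaller box and on a slightly larger one. The means of those two values can be made arbitrarily close. Therefore $\lambda(B(Q))=b(Q)$ almost surely, and $E\lambda=\ell_\varphi$.

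Since $\min(\beta(hQ),\beta(hQ^\perp))\le\log2$ for every $h$, at most one of $b(Q)$ and $b(Q^\perp)$ is positive. Their difference is
$$Y=\lim_{t\to\infty}e^{-t/2}s_t,$$
where $s_t$ solves (1.5) with $s_0=s(\varphi Q)$.

The derivative of $H(\chi)$ with respect to $s$ is $-s\chi(1-\chi)$. Hence
$$\int_{-\infty}^s H\,ds=2L(\chi)$$
is a scale function for (1.5). By the strong Markov property, $P(Y>0)$ and $P(Y<0)$ are affine functions of $L(\chi(\varphi Q))$.

The variable $Y$ has mean $s_0$ and variance at most $C(1+|s_0|)$. So $P(Y>0)$ tends to $1$ as $s_0\to+\infty$ and to $0$ as $s_0\to-\infty$, and the reverse holds for $P(Y<0)$. This proves (ii). It also shows that $Y\neq0$ almost surely. Thus, almost surely,
$$\text{for every }Q\text{ with vertices in }D,\text{ exactly one of }B(Q),\ B(Q^\perp)\text{ has positive mass.}\tag{5.1}$$

Two crossing geodesics of the support would lie in the interiors of $B(Q)$ and $B(Q^\perp)$ for some such $Q$. This contradicts (5.1), so the support is a lamination.

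Suppose that a complementary region had four ideal boundary points $a,b,c,d$, in cyclic order. Then no leaf would join the open arcs $(a,c)$ and $(c,a)$, and none would join $(b,d)$ and $(d,b)$. Take $Q$ with vertices in $D$, one in each of the arcs $(a,b)$, $(b,c)$, $(c,d)$, $(d,a)$. Both $B(Q)$ and $B(Q^\perp)$ would have zero mass, again contradicting (5.1). This proves (i).

For (iii), the joint law of finitely many $b(Q)$ is determined by a diffusion on some $M_N$. It therefore depends only on the class of $\varphi$. The mean $\ell_\varphi$ determines that class.

By the Markov property at time $1$, the law of $\lambda^\varphi$ is the mixture of the laws of $e^{-1/2}\lambda^h$, with $h$ distributed according to $\nu_1^\varphi$. The last assertion now follows from (0.2). ∎

**Remark 5.2.** The law of $\lambda^{\rm id}$ is thus a Möbius invariant probability measure on measured laminations which is quasi-invariant under $\rm WP$. A Möbius invariant random triangulation was constructed by other means by Curien and Werner [CW]. We do not identify the two objects, nor do we claim that $\lambda^\varphi$ generates the tail $\sigma$-field of the process.

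## References

[AB] Ahlfors L., Bers L.: Riemann's mapping theorem for variable metrics, Ann. of Math. **72** (1960), 385–404.

[AM1] Airault H., Malliavin P.: Unitarizing probability measures for representations of Virasoro algebra, J. Math. Pures Appl. **80** (2001), 627–667.

[AM2] Airault H., Malliavin P.: Quasi-invariance of Brownian measures on the group of circle homeomorphisms and infinite-dimensional Riemannian geometry, J. Funct. Anal. **241** (2006), 99–142.

[AR] Airault H., Ren J.: Modulus of continuity of the canonic Brownian motion "on" the group of diffeomorphisms of the circle, J. Funct. Anal. **196** (2002), 395–426.

[BE] Bakry D., Émery M.: Diffusions hypercontractives, Séminaire de Probabilités XIX, Lecture Notes in Math. **1123** (1985), 177–206.

[Bo] Bonahon F.: The geometry of Teichmüller space via geodesic currents, Invent. Math. **92** (1988), 139–162.

[BR] Bowick M.J., Rajeev S.G.: The holomorphic geometry of closed bosonic string theory and ${\rm Diff}\,S^1/S^1$, Nuclear Phys. B **293** (1987), 348–384.

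[Cu] Cui G.: Integrably asymptotic affine homeomorphisms of the circle and Teichmüller spaces, Sci. China Ser. A **43** (2000), 267–279.

[CW] Curien N., Werner W.: The Markovian hyperbolic triangulation, J. Eur. Math. Soc. **15** (2013), 1309–1341.

[DE] Douady A., Earle C.J.: Conformally natural extension of homeomorphisms of the circle, Acta Math. **157** (1986), 23–48.

[DG] Driver B.K., Gordina M.: Integrated Harnack inequalities on Lie groups, J. Differential Geom. **83** (2009), 501–550.

[DL] Driver B.K., Lohrenz T.: Logarithmic Sobolev inequalities for pinned loop groups, J. Funct. Anal. **140** (1996), 381–448.

[Dr] Driver B.K.: Integration by parts and quasi-invariance for heat kernel measures on loop groups, J. Funct. Anal. **149** (1997), 470–547.

[Fa] Fang S.: Canonical Brownian motion on the diffeomorphism group of the circle, J. Funct. Anal. **196** (2002), 162–179.

[Fn] Fan S.: Cameron–Martin theorem for SLE welding measures, arXiv:2611.24875 (2026).

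[FS] Fan S., Sung J.: Quasi-invariance for SLE welding measures, preprint (2025).

[FZ] Fang S., Zhang T.: Stochastic differential equations with non-Lipschitz coefficients: II. Dependence with respect to initial values, arXiv:math/0311034 (2003).

[KM] Kaimanovich V.A., Masur H.: The Poisson boundary of the mapping class group, Invent. Math. **125** (1996), 221–264.

[KY] Kirillov A.A., Yuriev D.V.: Kähler geometry of the infinite-dimensional homogeneous space $M={\rm Diff}_+(S^1)/{\rm Rot}(S^1)$, Funct. Anal. Appl. **21** (1987), 284–294.

[Ma] Malliavin P.: The canonic diffusion above the diffeomorphism group of the circle, C. R. Acad. Sci. Paris Sér. I **329** (1999), 325–329.

[Sh] Shen Y.: Weil–Petersson Teichmüller space, Amer. J. Math. **140** (2018), 1041–1074.

[TT] Takhtajan L.A., Teo L.-P.: Weil–Petersson metric on the universal Teichmüller space, Mem. Amer. Math. Soc. **183** (2006), no. 861.

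[W1] Wang F.-Y.: Logarithmic Sobolev inequalities on noncompact Riemannian manifolds, Probab. Theory Related Fields **109** (1997), 417–424.

[W2] Wang F.-Y.: *Analysis for diffusion processes on Riemannian manifolds*, World Scientific, 2014.

[WHS] Wu L., Hu Y., Shen Y.: Weil–Petersson Teichmüller space revisited, J. Math. Anal. Appl. **491** (2020), 124304.
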